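\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{The linear independence of $1$, $\log 2$ and $\pi^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By means of Hankel determinants attached to alternating series, we prove that $1$, $\log 2$ and $\pi^2$ are linearly independent over $\mathbb Q$, with an explicit measure. In particular, L\'evy's constant $\pi^2/(12\log 2)$ is irrational. More generally, $1$, $\log(1-1/z)$ and $\Li_2(1/z)$ are linearly independent over $\mathbb Q$ for every integer $z\ne0,1$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Few linear relations between zeta values and other classical constants have been ruled out. After the theorems of Ap\'ery \cite{ap} and of Ball and Rivoal \cite{br}, one source of progress has been the comparison of a series over the integers with its twist over the half-integers \cite{zud}. Rivoal and Zudilin \cite{rz} found in this way two irrational numbers among $\zeta(5),\zeta(7),\ldots,\zeta(69)$, and they pointed out that their argument does not give linear independence.

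The picture changed in 2026, when Fauzan \cite{fa} proved the irrationality of $\zeta(5)$ with Hankel determinants. His method has led to the linear independence over $\mathbb Q$ of $1,\zeta(2),\zeta(3)$ (Q.~Tang, as reported in \cite[\S1]{lai}) and of $1,\zeta(3),\zeta(4)$ (Lai \cite{lai}). It has also improved the results on lists of odd zeta values \cite{dav,flsz}. The triple $1,\zeta(2),L(2,\chi_{-3})$ had been treated earlier, by other means, in \cite{cdt}.

The difference between a series and its half-integer twist is an alternating series. It produces the numbers $\sum_{l\ge1}(-1)^{l-1}l^{-k}$, which are rational multiples of $\zeta(k)$ for $k\ge2$, while $k=1$ gives $\log2$. We prove that the first two of them are independent, together with $1$.

\begin{theo}\label{theo:1}
The numbers $1$, $\log 2$ and $\pi^2$ are linearly independent over $\mathbb Q$. Moreover,
$$
|b_0+b_1\log2+b_2\pi^2|>B^{-99}
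$$
for all integers $b_0,b_1,b_2$ such that $B=\max(|b_1|,|b_2|)$ is large enough.
\end{theo}

Thus L\'evy's constant $\pi^2/(12\log2)$, the almost sure exponential growth rate of the denominators of continued fractions, is irrational and is not a Liouville number. Also, $e^{\pi^2}$ is not a rational power of $2$.

Let $\Li_k(x):=\sum_{l\ge1}x^l/l^k$. Since $\Li_1(-1)=-\log2$ and $\Li_2(-1)=-\pi^2/12$, the first assertion of Theorem~\ref{theo:1} is the case $z=-1$ of the following result.

\begin{theo}\label{theo:2}
For every integer $z\ne0,1$, the numbers $1$, $\Li_1(1/z)$ and $\Li_2(1/z)$ are linearly independent over $\mathbb Q$.
\end{theo}

For instance, $z=2$ shows that $\pi^2-6\log^22\notin\mathbb Q+\mathbb Q\log2$.

Hata \cite{hata} proved the statement of Theorem~\ref{theo:2} for all integers $z\le-5$ and $z\ge7$, and we rely on his theorem in that range. Rhin and Viola \cite{rv} later reached the point $z=6$. We treat here all nine integers $z\ne0,1$ with $-4\le z\le6$. According to \cite[\S1]{lai}, Liu has recently obtained by Fauzan's method the irrationality of the single number $\Li_2(1/z)$ for every integer $z\neq0,1$. At $z=-1$ that statement is only the irrationality of $\pi^2$. A very general injectivity theorem for periods has also been proposed lately (see the account in \cite{atg}); we make no use of it.

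This note falls short of proving anything new about the odd zeta values themselves. For $z=-1$, the proof comes down to the inequality $2\log2>\frac43$. If one adjoins $\zeta(3)$, the same estimates replace $\frac43$ by $\frac{15}8$, and the argument fails.

Several ingredients are borrowed. The Hankel determinant of a functional with simple poles, and its estimation one residue class at a time, are due to Fauzan \cite{fa}. A hypothetical linear relation is built into such a functional in \cite{lai}. Non-vanishing is derived from a difference equation in \cite[\S5]{flsz} and \cite[\S2.5]{dav}, and the equilibrium measure that we use for $z<0$ occurs in \cite[\S2.4]{dav}. What we add is the twisted functional, which mixes weights $1$ and $2$, and its analysis at the primes dividing $z(z-1)$. Unlike Bernoulli numbers, its polynomial moments have no other prime in their denominators.

We define the functional and the determinants $\Delta_m$ in \S\ref{sec:1}. In \S\ref{sec:2} we show that they are rational and that no three consecutive ones vanish, and in \S\ref{sec:3} we bound their denominators. An integral representation is given in \S\ref{sec:4} and estimated in \S\ref{sec:5}. The two theorems are deduced in \S\ref{sec:6}.

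\section{Notations}\label{sec:1}

We fix an integer $z\ne0,1$ with $-4\le z\le6$. Let $a_0,a_1,a_2$ be integers with $(a_1,a_2)\ne(0,0)$, and put
$$
\varepsilon:=a_0+a_1\Li_1(1/z)+a_2\Li_2(1/z),\qquad H:=\max(|a_1|,|a_2|),\qquad \mathcal Df:=a_1f+a_2f'.
$$
For an integer $n\ge16$, let
$$
D(t):=(t-1)(t-2)\cdots(t-n),\qquad d_n:=\operatorname{lcm}\{1,2,\ldots,n\}.
$$
The symbols $\mathcal O$ and $o$ refer to $n\to+\infty$, and they are \emph{uniform in $a_0,a_1,a_2$}. We write $v_p$ for the $p$-adic valuation, and $V(J):=\prod_{j<j'}(j'-j)$ for the Vandermonde product of a finite set $J\subset\mathbb Z$.

Let $f$ be a rational function whose poles, if any, are simple and lie in $[1,+\infty)$. Its degree may be positive. We set
\begin{align}
S(f)&:=-\sum_{l=0}^\infty z^{-l}\,\mathcal Df(-l)&&\text{if } z\ge2,\label{eq:Spos}\\
S(f)&:=\frac1{2i\pi}\int_L\mathcal Df(t)\,\frac{\pi|z|^t}{\sin(\pi t)}\,dt&&\text{if } z\le-1,\label{eq:Sneg}
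\end{align}
where $L$ is the line $\operatorname{Re}(t)=\frac12$, oriented downwards. Finally, we define
$$
\Lambda(f):=S(f)-\varepsilon\sum_{j=1}^nz^j\Res_{t=j}f(t),
\qquad
\Delta_m:=\det\Big(\Lambda\Big(\frac{t^{h+k}}{D(t)}\Big)\Big)_{0\le h,k<m},
$$
with $\Delta_0:=1$. If $\varepsilon=0$, then $\Lambda=S$.

\section{Construction of non-zero rational determinants}\label{sec:2}

\begin{prop}\label{prop:1}
$(i)$ For $j=1,\ldots,n$, we have
\begin{equation}\label{eq:lambda}
\lambda_j:=\Lambda\Big(\frac1{t-j}\Big)=-a_0z^j+\sum_{l=1}^{j-1}z^l\Big(\frac{a_1}{l-j}-\frac{a_2}{(l-j)^2}\Big)\in d_n^{-2}\,\mathbb Z.
\end{equation}

$(ii)$ Let $F$ be a rational function whose poles, if any, are simple and lie in the set $\{2,\ldots,n\}\cup(n+2,+\infty)$. Then
\begin{equation}\label{eq:diff}
\Lambda\big(zF(t+1)-F(t)\big)=-z\,\mathcal DF(1).
\end{equation}

$(iii)$ All the $\Delta_m$ are rational, and at least one of $\Delta_{n-2}$, $\Delta_{n-1}$, $\Delta_n$ is non-zero.
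\end{prop}

\begin{proof}
$(i)$ For real $x\ge1$,
$$
S\Big(\frac1{t-x}\Big)=\varphi(x):=\sum_{l=0}^\infty z^{-l}\Big(\frac{a_1}{x+l}+\frac{a_2}{(x+l)^2}\Big).
$$
This is the definition when $z\ge2$. When $z\le-1$ we move $L$ to the left, noting that the kernel $\pi|z|^t/\sin(\pi t)$ has residue $z^l$ at the integer $l$. Hence
$$
\varphi(j)=z^j\Big(\varepsilon-a_0-\sum_{l=1}^{j-1}z^{-l}\Big(\frac{a_1}l+\frac{a_2}{l^2}\Big)\Big),
$$
and \eqref{eq:lambda} follows on changing $l$ into $j-l$.

\medskip
$(ii)$ A pole $j\in\{2,\ldots,n\}$ of $F$ contributes to the sum of residues in $\Lambda$ with the factor $z\cdot z^{j-1}-z^j=0$. So we may replace $\Lambda$ by $S$. For $z\ge2$ the series telescopes. For $z\le-1$, the shift $t\mapsto t+1$ multiplies the kernel by $z$. We therefore obtain the integral \eqref{eq:Sneg} for $F$ along $L+1$ minus the same integral along $L$, and this is minus the residue at $t=1$.

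\medskip
$(iii)$ Let $\delta f(t):=f(t+1)-f(t)$. For a polynomial $f$, the equation $zF(t+1)-F(t)=f(t)$ has a polynomial solution, and \eqref{eq:diff} gives
\begin{equation}\label{eq:poly}
\Lambda(f)=\sum_{k=0}^{\deg f}\Big(\frac z{1-z}\Big)^{k+1}\,\mathcal D\delta^kf(1).
\end{equation}
Together with \eqref{eq:lambda}, this shows that $\Delta_m\in\mathbb Q$.

Assume that $\Delta_{n-2}=\Delta_{n-1}=\Delta_n=0$, and let $r\le n-3$ be the largest index below $n$ with $\Delta_r\ne0$. There is a monic polynomial $Q$ of degree $r$ such that $\Lambda(t^kQ/D)=0$ for $k<r$. Suppose that there is an exponent $e$ with $\Lambda(t^eQ/D)\ne0$, and take the least one. In the basis $1,\ldots,t^{r-1},Q,tQ,\ldots,t^{e-r}Q$, we find
$$
\Delta_{e+1}=\pm\Delta_r\,\Lambda(t^eQ/D)^{e+1-r}\ne0,
$$
so that $e\ge n$. In all cases, $\Lambda(t^kQ/D)=0$ for $k\le r+2$. It follows that, for real $x>n$ and any polynomial $P$ of degree at most $r+3$,
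\begin{equation}\label{eq:orth}
\Lambda\Big(\frac{P(t)Q(t)}{D(t)(t-x)}\Big)=P(x)g(x),\qquad\text{where } g(x):=\Lambda\Big(\frac{Q(t)}{D(t)(t-x)}\Big).
\end{equation}

For $x>n+2$, we apply \eqref{eq:diff} to
$$
F(t):=\frac{(t-1)^3Q(t-1)Q(t)}{D(t)(t-x)},\quad\text{for which}\quad
F(t+1)=\frac{t^2(t-n)Q(t+1)Q(t)}{D(t)(t-x+1)}.
$$
As $F$ has a double zero at $1$, we get from \eqref{eq:orth}
$$
z(x-1)^2(x-1-n)Q(x)g(x-1)=(x-1)^3Q(x-1)g(x).
$$
In other words, $G:=gD/Q$ satisfies $G(x+1)=zG(x)$ for all large $x$. By partial fractions in $t$, we have $G=\varphi+\varrho$ with a rational function $\varrho$. Therefore
$$
z^{-1}\varrho(x+1)-\varrho(x)=\varphi(x)-z^{-1}\varphi(x+1)=\frac{a_1}x+\frac{a_2}{x^2}.
$$
The right-hand side has exactly one pole, at $0$. So $\varrho$ has integer poles; let $\alpha$ be the least and $\beta$ the greatest of them. The left-hand side then has poles at the two distinct points $\alpha-1$ and $\beta$, a contradiction.
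\end{proof}

From now on, $m\in\{n-2,n-1,n\}$ is chosen so that $\Delta_m\neq0$.

\section{Denominators of $\Delta_m$}\label{sec:3}

\begin{prop}\label{prop:2}
Let $p$ be a prime number.

$(i)$ If $p\nmid z-1$, then $v_p(\Delta_m)\ge-2n\,v_p(d_n)-2v_p(n!)$.

$(ii)$ If $p>n/3$, then $v_p(\Delta_m)\ge-3\max(n-p,0)$.

$(iii)$ If $p\mid z-1$, then $v_p(\Delta_m)\ge-\frac14v_p(z-1)\,n^2-\mathcal O(n\log n)$.

$(iv)$ If $p\mid z$, then $v_p(\Delta_m)\ge\frac16v_p(z)\,n^2-\mathcal O(n\log n)$.

\smallskip\noindent
Consequently,
\begin{equation}\label{eq:lower}
\log|\Delta_m|\ge-\big(\tau(z)+o(1)\big)n^2,\qquad \tau(z):=\frac43+\frac14\log|z-1|-\frac16\log|z|.
\end{equation}
\end{prop}

\begin{proof}
We use three standard facts.
\begin{itemize}
\item[(a)] Let $Q$ be an integer-valued polynomial of degree at most $n$, and let $j\in\mathbb Z$. Then $d_n(Q(t)-Q(j))/(t-j)$ and $d_nQ'(t)$ are integer-valued. (Expand $Q$ in the polynomials $\binom{t-j}k=\frac{t-j}k\binom{t-j-1}{k-1}$.)
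\item[(b)] If $J\subset\mathbb Z$ has $r$ elements, then every $r\times r$ minor of $(j^k)_{j\in J,\,k\ge0}$ is a multiple of $V(J)$, which is a multiple of $\prod_{k<r}k!$.
\item[(c)] The determinant of a sum of $m\times m$ matrices is a signed sum of products of minors, one from each summand, whose sizes add up to $m$.
\end{itemize}

$(i)$ Let $Q_0,\ldots,Q_{m-1}$ be polynomials, $Q_k$ having degree $k$ and leading coefficient $c_k/k!$ with $c_k\ne0$. For $h<n$ we have
$$
\frac{t^h}{D(t)}=\sum_{j=1}^n\frac{j^h}{D'(j)(t-j)}.
$$
If $J\subset\{1,\ldots,n\}$ has complement $J^c$, then $V(J)/\prod_{j\in J}|D'(j)|=V(J^c)/\prod_{k<n}k!$. The Cauchy--Binet formula thus gives
\begin{equation}\label{eq:CB}
\Delta_m\prod_{k=0}^{m-1}c_k\prod_{k=m}^{n-1}k!=\sum_{|J|=m}\pm V(J^c)\det\Big(\Lambda\Big(\frac{Q_k(t)}{t-j}\Big)\Big)_{j\in J,\ 0\le k<m}.
\end{equation}
Take $Q_k(t)=\binom tk$, so that $c_k=1$, and write
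\begin{equation}\label{eq:split}
\Lambda\Big(\frac{Q_k(t)}{t-j}\Big)=Q_k(j)\lambda_j+\Lambda\Big(\frac{Q_k(t)-Q_k(j)}{t-j}\Big).
\end{equation}
By \eqref{eq:lambda}, \eqref{eq:poly} and (a), this number lies in $d_n^{-2}\mathbb Z_p$ when $p\nmid z-1$. Since $n-m\le2$, the claim follows.

\medskip
$(ii)$ The matrix that defines $\Delta_m$ equals
\begin{equation}\label{eq:decomp}
M_\infty+\sum_{j=1}^n\frac{\lambda_j}{D'(j)}\,N_j,\qquad N_j:=(j^{h+k})_{0\le h,k<m}.
\end{equation}
Here $N_j$ has rank one, and the entry $(h,k)$ of $M_\infty$ is the value of $\Lambda$ at the polynomial part of $t^{h+k}/D(t)$. That polynomial has integer coefficients. Since $p>5\ge|z-1|$, the matrix $M_\infty$ is $p$-integral by \eqref{eq:poly}. If $p>n$, so are all the other terms.

Let $n/3<p\le n$, so that $p^2>n$. For $c\in\{1,\ldots,p\}$, let $\nu=\nu_c\in\{1,2,3\}$ be the number of $j\in\{1,\ldots,n\}$ with $j\equiv c\pmod p$. We first note that $\sum_{j\equiv c}N_j/D'(j)$ is $p$-integral. Indeed, put $D_c(t):=\prod_{j\equiv c}(t-j)$. Then $D/D_c$ is invertible in $\mathbb Z_p[t]/(D_c)$. For $P\in\mathbb Z[t]$, Lagrange interpolation shows that $\sum_{j\equiv c}P(j)/D'(j)$ is the coefficient of $t^{\nu-1}$ in the representative of degree less than $\nu$ of $P\cdot(D/D_c)^{-1}$.

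Moreover $\lambda_c\in\mathbb Z_p$ by \eqref{eq:lambda}. Hence \eqref{eq:decomp} is the sum of a $p$-integral matrix and of the matrices
$$
M_c:=\sum_{j\equiv c,\ j\ne c}\frac{\lambda_j-\lambda_c}{D'(j)}\,N_j,\qquad c=1,\ldots,p.
$$
The rank of $M_c$ is at most $\nu-1$. As $v_p(D'(j))=\nu-1$, each coefficient in this sum has valuation at least $-\nu-1$. If $J$ consists of $r$ integers congruent modulo $p$, then $v_p(V(J)^2)\ge r(r-1)$. By the Cauchy--Binet formula and (b), the minors of $M_c$ of size $r\le\nu-1$ have valuation at least
$$
r(r-1)-r(\nu+1)\ge-3(\nu-1).
$$
(For $(\nu,r)=(2,1),(3,1),(3,2)$, the left-hand side is $-3,-4,-6$.) We conclude by (c), because $\sum_c(\nu_c-1)=n-p$.

\medskip
$(iii)$ Let $v:=v_p(z-1)$ and $\theta:=v-\frac1{p-1}\ge0$. Recall that $v_p(k!)=\frac k{p-1}+\mathcal O(\log n)$ for $k\le n$. For such $k$, \eqref{eq:poly} and (a) give
$$
v_p\Big(\Lambda\Big(k!\binom tk\Big)\Big)\ge v_p(k!)-v(k+1)-v_p(d_n)=-\theta k-\mathcal O(\log n).
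$$
The same bound therefore holds for every polynomial of degree $k$ in $\mathbb Z[t]$. Thus the entry $(h,k)$ of $M_\infty$, which is $0$ when $h+k<n$, has valuation at least $-\theta(h+k-n)-\mathcal O(\log n)$. In a minor of size $s$, the row and column indices add up to at most $2sn-s^2$. Such a minor of $M_\infty$ has valuation at least
$$
-\theta s(n-s)-\mathcal O(n\log n).
$$
On the other hand, $v_p(D'(j))\le v_p(n!)\le\frac n{p-1}$ and $v_p(\lambda_j)\ge-\mathcal O(\log n)$. By the Cauchy--Binet formula and (b), a minor of size $r$ of the sum over $j$ in \eqref{eq:decomp} has valuation at least
$$
-\frac{r(n-r)}{p-1}-\mathcal O(n\log n).
$$
When $r+s=m$, we have $s(n-s)=r(n-r)+\mathcal O(n)$, so the two bounds add up to $-vr(n-r)-\mathcal O(n\log n)$. The claim follows from (c) and $r(n-r)\le n^2/4$.

\medskip
$(iv)$ Since $p\mid z$, for a polynomial $f$ the series $F(t)=-\sum_{l\ge0}z^lf(t+l)$ converges coefficientwise in $\mathbb Q_p[t]$. It is the unique polynomial solution of $zF(t+1)-F(t)=f(t)$. By \eqref{eq:diff},
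\begin{equation}\label{eq:padic}
\Lambda(f)=\sum_{l=1}^\infty z^l\,\mathcal Df(l)\quad\text{in }\mathbb Q_p,\qquad f\in\mathbb Q[t].
\end{equation}
We now use \eqref{eq:CB} with the integer-valued polynomials
$$
Q_k(t):=\binom{t-1}{\lfloor k/3\rfloor}\binom{t-1}{\lfloor(k+1)/3\rfloor}\binom{t-1}{\lfloor(k+2)/3\rfloor}.
$$
Here $c_k$ is a trinomial coefficient, so $v_p(c_k)=\mathcal O(\log n)$. The polynomial $Q_k$ has triple zeros at $1,\ldots,q$, where $q:=\lfloor k/3\rfloor$. We claim that $f(t):=Q_k(t)/(t-j)$ satisfies
\begin{equation}\label{eq:claim}
\Lambda(f)\in z^qd_n^{-2}\,\mathbb Z_p\qquad\text{for } j=1,\ldots,n.
\end{equation}
In all cases $\mathcal Df(l)=0$ for $l=1,\ldots,q$. If $j\le q$, then $f$ is a polynomial, and \eqref{eq:claim} follows from \eqref{eq:padic} and (a). If $j>q$, we insert \eqref{eq:lambda} and \eqref{eq:padic} in \eqref{eq:split}. The terms with $l\le q$ combine into $\sum_{l\le q}z^l\mathcal Df(l)=0$, and all the other terms lie in $z^qd_n^{-2}\mathbb Z_p$. This proves \eqref{eq:claim}, and hence $(iv)$, as $\sum_{k<m}\lfloor k/3\rfloor=n^2/6+\mathcal O(n)$.

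\medskip
Finally, $\log|\Delta_m|=\sum_pv_p(\Delta_m)\log p$. We use $(iii)$ and $(iv)$ for the primes dividing $z(z-1)$, then $(i)$ for the other primes $p\le n/3$, and $(ii)$ for $p>n/3$. By the prime number theorem,
$$
2n\sum_{p\le n/3}v_p(d_n)\log p\sim\frac23n^2,\qquad 3\sum_{n/3<p\le n}(n-p)\log p\sim\frac23n^2.
$$
Since $\log n!=o(n^2)$, we obtain \eqref{eq:lower}.
\end{proof}

\section{Complex integral representation of $\Delta_m$}\label{sec:4}

If $z\le-1$, we put
$$
\Sigma:=\mathbb R,\qquad y(t):=\frac{t-\frac12}{in},\qquad W(y):=\pi|y|+\frac12\int_0^1\log(x^2+y^2)\,dx.
$$
If $z\ge2$, we fix a real number $w>0$ such that
\begin{equation}\label{eq:w}
\gamma:=w-\log(1+w)\le\log z,
\end{equation}
and we put
$$
\Sigma:=[0,+\infty),\qquad y(t):=-\frac tn,\qquad W(y):=\gamma y+\int_0^1\log(x+y)\,dx.
$$
In both cases $W(0)=-1$.

\begin{prop}\label{prop:3}
We have
\begin{equation}\label{eq:heine}
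\Delta_m=\frac1{m!}\int\!\cdots\!\int\prod_{1\le h<k\le m}(t_h-t_k)^2\,d\mu(t_1)\cdots d\mu(t_m)
\end{equation}
for a complex measure $\mu=\mu_1+\mu_2$ with the following properties.

$(i)$ If $z\le-1$, then $\mu_1$ is carried by $L$, and $|d\mu_1|\le Hn^{-n+\mathcal O(1)}e^{-nW(y)}\,dy$ with $y=y(t)$.

$(ii)$ If $z\ge2$, then $\mu_1$ is carried by the circles $|t+l|=\frac12$, $l=0,1,2,\ldots$\,. Its total variation on the circle of centre $-l$ is at most $Hn^{-n+\mathcal O(1)}e^{-nW(l/n)}$.

$(iii)$ The measure $\mu_2$ consists of the masses $-\varepsilon z^j/D'(j)$ at the points $j=1,\ldots,n$.
\end{prop}

\begin{proof}
Formula \eqref{eq:heine} is Heine's identity. It holds as soon as $\Lambda(P/D)=\int P\,d\mu$ for all polynomials $P$, so we need $S(P/D)=\int P\,d\mu_1$.

For $z\le-1$, an integration by parts in \eqref{eq:Sneg} moves the derivative onto the kernel. This gives $|d\mu_1|\le\mathcal O(H)\,e^{-\pi n|y|}|D(t)|^{-1}|dt|$ on $L$. For $z\ge2$, we express each term of \eqref{eq:Spos} by Cauchy's formula. This gives $|d\mu_1|\le\mathcal O(H)\,e^{-\gamma l}|D(t)|^{-1}|dt|$ on the circle of centre $-l$.

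Let $\chi(x):=\frac12\log(x^2+n^2y^2)$ in the first case, and $\chi(x):=\log(x+l)$ in the second. This function increases for $x>0$, and $\chi(n)-\chi(\frac12)\le\log(2n)$. Hence
$$
\log|D(t)|\ge\sum_{j=1}^n\chi\big(j-\tfrac12\big)\ge\chi\big(\tfrac12\big)+\int_{1/2}^{n-1/2}\chi(x)\,dx\ge\int_0^n\chi(x)\,dx-\tfrac12\log(2n),
$$
and the estimates follow.
\end{proof}

\section{Asymptotic behavior of $\Delta_m$}\label{sec:5}

\begin{prop}\label{prop:4}
Assume that $\varepsilon=0$, or that $z=-1$ and $|\varepsilon|\le(25e^2)^{-n}$. Then
$$
\log|\Delta_m|\le n\log H-\big(\kappa+o(1)\big)n^2,
$$
where
$$
\kappa:=\frac94\log2\quad\text{if } z\le-1,\qquad\qquad\kappa:=\frac{1+\log\big(w(w+1)\big)}2\quad\text{if } z\ge2.
$$
\end{prop}

\begin{proof}
For $b>0$, let $\omega_b$ be the arcsine probability measure on the interval $\Sigma\cap[-b,b]$. Its potential $\int\log|y-y'|\,d\omega_b(y')$ equals $\log\rho_b$ on this interval, where $\rho_b$ is a quarter of the length. At the points $y\in\Sigma$ with $|y|>b$, it equals $\log\rho_b+g_b(y)$, with a positive function $g_b$ recalled below.

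We shall give an increasing function $u$ on $[0,+\infty)$, with $u(0)=0$ and $u(b_*)=1$ for some $b_*$, such that
\begin{equation}\label{eq:abel}
W(y)=-1+2\int_0^{|y|}g_b(y)\,du(b),\qquad y\in\Sigma.
\end{equation}
Then $\sigma:=\int_0^{b_*}\omega_b\,du(b)$ is a probability measure. Its potential $U(y):=\int\log|y-y'|\,d\sigma(y')$ is continuous on $\mathbb C$, and $U(y)-\log|y|$ tends to $0$ at infinity. Hence $U$ is uniformly continuous and bounded below. By \eqref{eq:abel} and an integration by parts,
\begin{equation}\label{eq:ell}
2U(y)-W(y)\le\ell:=1+2\log\rho_{b_*}-2\int_0^{b_*}u(b)\frac{db}b,\qquad y\in\Sigma.
\end{equation}
The mutual energy of $\omega_b$ and $\omega_{b'}$ is $\log\rho_{\max(b,b')}$, so that
\begin{equation}\label{eq:I}
I:=\iint\log|y-y'|\,d\sigma(y)\,d\sigma(y')=\log\rho_{b_*}-\int_0^{b_*}u(b)^2\frac{db}b.
\end{equation}

\medskip
\noindent$\bullet$ Case $z\le-1$. Here $\rho_b=b/2$ and $g_b(y)=\arcosh(|y|/b)$. We take
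$$
u(b):=\tfrac12\big(3b+1-\sqrt{1+b^2}\big),\qquad b_*=\tfrac34.
$$
Both sides of \eqref{eq:abel} are even, equal $-1$ at $0$, and have derivative $\frac{3\pi}2-\arctan y$ for $y>0$. So \eqref{eq:abel} holds. With $r:=\sqrt{1+b^2}$, we have $(r-1)^2=b^2-2(r-1)$ and
$$
\int_0^{3/4}(r-1)\frac{db}b=\frac14-\log\frac98,\qquad\int_0^{3/4}(r-1)\,db=\frac12\log2-\frac9{32}.
$$
Therefore
$$
\int_0^{b_*}u\,\frac{db}b=1+\frac12\log\frac98,\qquad\int_0^{b_*}u^2\frac{db}b=1+\frac12\log\frac98-\frac34\log2.
$$
This gives $\ell=-1-3\log2$ and $I=-1-\frac34\log2$, so $\ell-I=-\kappa$.

\medskip
\noindent$\bullet$ Case $z\ge2$. Here $\rho_b=b/4$ and $g_b(y)=2\arcosh\sqrt{y/b}$. We take
$$
u(b):=\frac{\gamma b}4+\frac12\int_0^1\Big(1-\sqrt{\frac x{x+b}}\,\Big)dx=\frac{1-r+bT}2,
$$
where now $r:=\sqrt{1+b}$ and $T:=\frac\gamma2+\frac12\log\frac{r+1}{r-1}$. Since
$$
\int_0^y\frac{db}{(x+b)^{3/2}\sqrt{y-b}}=\frac{2\sqrt y}{(x+y)\sqrt x},
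$$
both sides of \eqref{eq:abel} have derivative $\gamma+\int_0^1\frac{dx}{x+y}$, and \eqref{eq:abel} holds again. The equation $u(b)=1$ reads $(r-1)T=1$. By \eqref{eq:w}, its solution is given by $r=1+2/w$. One checks by differentiation, using $dT/dr=-1/b$, that
\begin{align*}
\int_0^bu(\beta)\frac{d\beta}\beta&=u+\log\frac{1+r}2,\\
\int_0^bu(\beta)^2\frac{d\beta}\beta&=\frac{u^2}2+\frac{r-1}4\big((r-1)T-1\big)+\frac12\log\frac{1+r}2.
\end{align*}
This gives $\ell=-1-2\log w$ and $I=-\frac12-\log w+\frac12\log(1+1/w)$, so $\ell-I=-\kappa$.

\medskip
We return to the general case. Let $y_1,\ldots,y_m\in\mathbb C$, and let $\xi$ be the sum of the uniform probability measures on the circles $|y-y_k|=1/n$. The signed measure $\eta:=\xi-m\sigma$ has compact support, finite energy and total mass $0$. For such measures, $\iint\log|y-y'|\,d\eta(y)\,d\eta(y')\le0$; see \cite[Lemma I.1.8]{st}. Each circle has energy $-\log n$. By subharmonicity, the circles of centres $y_h$ and $y_k$ have mutual energy at least $\log|y_h-y_k|$. As $U$ is uniformly continuous and bounded below, and $0\le n-m\le2$, we obtain
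$$
2\sum_{h<k}\log|y_h-y_k|\le2n\sum_{k=1}^mU(y_k)-n^2I+o(n^2),
$$
uniformly in $y_1,\ldots,y_m$. Inserting this in \eqref{eq:heine} with $y_k=y(t_k)$ yields
\begin{equation}\label{eq:final}
|\Delta_m|\le n^{m(m-1)}e^{-n^2I+o(n^2)}\Big(\int e^{2nU(y(t))}\,|d\mu(t)|\Big)^m.
\end{equation}

On $\Sigma$, we have $e^{n(2U-W)}\le e^{(n-1)\ell}e^{2U-W}$ by \eqref{eq:ell}, and $e^{2U-W}$ decays exponentially. By Proposition~\ref{prop:3} and the uniform continuity of $U$, the measure $\mu_1$ thus contributes at most $Hn^{-n}e^{n\ell+o(n)}$ to the integral in \eqref{eq:final}.

If $\varepsilon=0$, then $\mu_2=0$. Otherwise $z=-1$. The points $y(1),\ldots,y(n)$ are then purely imaginary and of modulus less than $1$, while $\sigma$ is carried by $[-\frac34,\frac34]$. Hence $e^{2U}\le\frac{25}{16}$ at these points. Also
$$
\sum_{j=1}^n\frac1{|D'(j)|}=\frac{2^{n-1}}{(n-1)!}\le n\Big(\frac{2e}n\Big)^n.
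$$
So $\mu_2$ contributes at most
$$
(25e^2)^{-n}\Big(\frac{25}{16}\Big)^nn\Big(\frac{2e}n\Big)^n=n^{1-n}(8e)^{-n}=n^{1-n}e^{n\ell}.
$$
In all cases, \eqref{eq:final} gives $|\Delta_m|\le H^ne^{(\ell-I)n^2+o(n^2)}$, as required.
\end{proof}

\section{Proof of Theorems \ref{theo:1} and \ref{theo:2}}\label{sec:6}

Under the hypothesis of Proposition~\ref{prop:4}, comparison with \eqref{eq:lower} gives
\begin{equation}\label{eq:compare}
\log H\ge\big(\kappa-\tau(z)+o(1)\big)n.
\end{equation}
For $z=2$ we take $w=\frac53$, so that $\gamma\approx0.6858<\log2$. For $3\le z\le6$ we take $w=\frac94$, so that $\gamma\approx1.0713<\log3$. The resulting values, rounded to three decimals, are as follows.
$$
\begin{array}{c|ccccccccc}
z&-4&-3&-2&-1&2&3&4&5&6\\ \hline
\kappa&1.560&1.560&1.560&1.560&1.246&1.495&1.495&1.495&1.495\\
\tau(z)&1.505&1.497&1.492&1.507&1.218&1.324&1.377&1.412&1.437
\end{array}
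$$
In each case $\kappa>\tau(z)$.

A non-trivial linear relation over $\mathbb Q$ between $1$, $\Li_1(1/z)$ and $\Li_2(1/z)$ would provide integers $a_0,a_1,a_2$ with $(a_1,a_2)\ne(0,0)$ and $\varepsilon=0$. Then \eqref{eq:compare} would hold as $n\to+\infty$ with $H$ fixed, which is impossible. Together with Hata's theorem for $z\le-5$ and $z\ge7$, this proves Theorem~\ref{theo:2}.

Now let $z=-1$, so that
$$
\kappa-\tau(-1)=2\log2-\frac43=0.05296\ldots
$$
Given $b_0,b_1,b_2$, put $a_0=b_0$, $a_1=-b_1$ and $a_2=-12b_2$. Then $\varepsilon=b_0+b_1\log2+b_2\pi^2$ and $B\le H\le12B$. Choose $n=\lceil(\log H)/0.0529\rceil$. The term $o(1)$ in \eqref{eq:compare} is uniform in $a_0,a_1,a_2$, so \eqref{eq:compare} fails when $B$ is large. Hence the hypothesis of Proposition~\ref{prop:4} fails too, that is, $|\varepsilon|>(25e^2)^{-n}$. Since $\log(25e^2)/0.0529<98.7$, we conclude that
$$
|b_0+b_1\log2+b_2\pi^2|>(25e^2)^{-1}(12B)^{-98.7}>B^{-99}
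$$
for all large $B$. This completes the proof of Theorem~\ref{theo:1}.

\def\refname{Bibliography}
\bigskip
\noindent 2020 \emph{Mathematics Subject Classification}. 11J72, 11J82, 11M06, 33B30.

\end{document}
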